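\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\QH}{\mathrm{QH}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\ttt}{\mathbf{t}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\Fl}{\mathcal{F}\ell}

\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\newtheorem{headcor}[headthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
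\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Log-concavity of Schubert classes and their structure constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schubert calculus, Gromov--Witten invariants, equivariant cohomology, covolume polynomials, Richardson polynomials, Grothendieck polynomials, log-concavity}
\subjclass[2020]{14M15, 14N15, 14N35, 14C17, 05E14}

\begin{abstract}
We prove two kinds of log-concavity in the classical and quantum Schubert calculus of an arbitrary flag variety $G/P$.
First, the structure constants along strings of simple reflections are the coefficients of a covolume polynomial.
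They therefore satisfy Okounkov's inequality in these directions, in every Lie type.
Second, the Schubert classes themselves are log-concave along each string, in the order given by Schubert positivity.
The second result comes from Hodge--Riemann relations for covolume polynomials whose coefficients are cohomology classes.
These relations also give Schubert positive inequalities for equivariant classes of varieties of matrices, for double Richardson polynomials, and for Grothendieck polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Okounkov \cite{Oko03} conjectured that Littlewood--Richardson coefficients are log-concave functions of their three partitions.
Chindris, Derksen, and Weyman \cite{CDW07} showed that this is false in general.
Huh, Matherne, M\'esz\'aros, and St.~Dizier \cite{HMMS22} then proved it for Kostka numbers along root directions, using the Lorentzian polynomials of Br\"and\'en and Huh \cite{BH20}.
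Their work has been extended considerably.
Cid-Ruiz, Li, and Matherne \cite{CLM24} proved that, after a change of signs, the equivariant class of any irreducible torus-stable variety of matrices is a \emph{covolume polynomial} in the sense of Aluffi \cite{Alu24}, and they applied this to double Richardson polynomials.
Nguyen-Dang and Wang \cite{NW26} proved that normalized Schubert polynomials and normalized homogenized Grothendieck polynomials are Lorentzian.

These theorems concern the monomial coefficients of polynomials in type $A$.
We address two questions about Schubert calculus itself.
Which form of Okounkov's inequality holds for the structure constants of an arbitrary flag variety?
And do such inequalities hold between cohomology classes, and not only between numbers?
For Grassmannians, inequalities of the second kind were proved combinatorially by Lam, Postnikov, and Pylyavskyy \cite{LPP07}.

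Let $X=G/P$ be a complex flag variety.
Let $\sigma_u$ be the Schubert class of codimension $\ell(u)$ indexed by a minimal coset representative $u\in W^P$, and write the quantum product as
\[
\sigma_u*\sigma_v\;=\;\sum_{w,d}N_{u,v}^{w,d}\,q^d\sigma_w .
\]
The numbers $N_{u,v}^{w,0}$ are the classical Schubert structure constants.
We say that an ordered pair $(s,t)$ of simple reflections is \emph{adapted to $u$} if $st$ has order three and
\[
tsu\;<\;su\;<\;u\;<\;tu .
\]
On a Grassmannian, $su$ and $tsu$ then arise from $u$ by deleting one and two boxes from a row or from a column.

\begin{headthm}[Theorem \ref{thm:constants}, Corollary \ref{cor:constants}]\label{A}
Let $u,v,w\in W^P$ and let $d$ be any degree.
\begin{enumerate}[\rm (i)]
\item If $(s,t)$ is adapted to $u$ and $(s',t')$ is adapted to $v$, then
\[
\big(N_{su,\,s'v}^{w,d}\big)^2\;\ge\;N_{tsu,\,v}^{w,d}\;N_{u,\,t's'v}^{w,d}.
\]
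\item If $(s,t)$ and $(s',t')$ are both adapted to $u$, and $s,t$ commute with $s',t'$, then
\[
\big(N_{ss'u,\,v}^{w,d}\big)^2\;\ge\;N_{tsu,\,v}^{w,d}\;N_{t's'u,\,v}^{w,d}.
\]
\end{enumerate}
\end{headthm}

We prove more: all three indices may move simultaneously along commuting strings of any length, and the resulting generating function is a covolume polynomial.
In particular, the set on which these structure constants are nonzero is M-convex.
Our second result is an inequality in the quantum cohomology ring.

\begin{headthm}[Theorem \ref{thm:classes}]\label{B}
If $(s,t)$ is adapted to $u$, then
\[
\sigma_{su}*\sigma_{su}\;-\;\sigma_u*\sigma_{tsu}
\]
is a nonnegative combination of the classes $q^d\sigma_w$.
\end{headthm}

The condition $u<tu$ cannot be dropped (Example \ref{ex:adapted}), but both theorems have versions for arbitrary $u$ in which the middle term becomes a sum.
Theorem \ref{B} follows from a statement about all irreducible varieties.
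Let $\PP^\mm=\PP^{m_1}\times\cdots\times\PP^{m_p}$, with hyperplane classes $\hh=(h_1,\dots,h_p)$.

\begin{headthm}[Corollary \ref{cor:HR}]\label{C}
Let $Z\subset X\times\PP^\mm$ be an irreducible subvariety, and write $[Z]=\sum_\alpha f_\alpha\otimes\hh^\alpha$ with $f_\alpha\in\HH^\bullet(X)$.
For all $\alpha\in\NN^p$ and $\xi\in\RR^p$, the class
\[
\sum_{i,j=1}^p\xi_i\xi_j\,\big(f_{\alpha-\ee_i}f_{\alpha-\ee_j}-f_\alpha f_{\alpha-\ee_i-\ee_j}\big)
\]
is a nonnegative combination of Schubert classes.
The same holds for the quantum product.
\end{headthm}

Thus the Hodge--Riemann relations in degree one hold separately in each Schubert coefficient.
We apply this to the equivariant classes studied in \cite{CLM24} (Theorem \ref{thm:matrices}).
Here are the consequences for the double Richardson polynomials $\fR_{w/u}(\xx,\yy)$ and the Grothendieck polynomials $\fG_w(\xx)$.

\begin{headcor}[Corollary \ref{cor:Richardson}, Theorem \ref{thm:Grothendieck}]\label{D}
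Let the sequence of polynomials $(f_k(\xx))_k$ be one of the following:
\begin{enumerate}[\rm (i)]
\item the coefficients of $\yy^{\alpha+k\ee_i}$ in $\fR_{w/u}(\xx,-\yy)$, for fixed $\alpha$ and $i$;
\item the coefficients of $z^k$ in $\fR_{w/u}(x_1+z,\dots,x_n+z,\mathbf 0)$;
\item the homogeneous components of $\fG_w(\xx)$ of degree $\ell(w)+k$, multiplied by $(-1)^k$.
\end{enumerate}
Then $f_kf_l-f_{k-1}f_{l+1}$ is a nonnegative combination of Schubert polynomials for all $k\le l$.
\end{headcor}

Part (iii) lifts to the Schubert basis the numerical inequalities between homogeneous components that follow from \cite{NW26}.
Numerical inequalities for derived classes as in part (ii) are due to Ross and Toma \cite{RT23} for Schur polynomials and to Li \cite{Li26} for Schubert polynomials.
Ross and Wu \cite{RW24} raised the corresponding question of Schur positivity.

Our proofs rest on the Hodge index theorem and on a lemma of Grund, Huh, Micha\l ek, S\"uss, and Wang \cite{GHMSW25} about general translates.
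For Theorem \ref{A} we sweep a Schubert variety by a parabolic subgroup, which places a whole box of Schubert classes in the class of one irreducible variety.
For Theorem \ref{C} we apply the Hodge index theorem on a cycle in $Z\times Z$ whose class is symmetric in the two factors, and use that antisymmetric divisors cannot have positive square.
A similar doubling of variables is used for matroid polynomials in \cite{CCLW26}.

We do not obtain log-concavity in arbitrary directions.
For structure constants this is false by \cite{CDW07}.
For classes, it fails in the generality of Theorem \ref{C} already in the direction $\ee_i-\ee_j$ (Example \ref{ex:root}).
We do not know whether it holds for Schubert classes (Question \ref{q}).

\medskip
\noindent\textbf{Outline.}
Section \ref{sec:prelim} fixes notation and collects the operations that preserve classes of irreducible varieties.
Theorem \ref{C} is proved in Section \ref{sec:HR}, and Theorems \ref{A} and \ref{B} in Section \ref{sec:Schubert}.
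Section \ref{sec:equiv} treats equivariant classes and proves Corollary \ref{D}.

\section{Preliminaries}\label{sec:prelim}

We work over $\CC$, and cohomology has real coefficients.
We write $[m]=\{1,\dots,m\}$ and denote the standard basis of $\ZZ^p$ by $\ee_1,\dots,\ee_p$.
Coefficients of a polynomial indexed outside its support are zero.

\subsection{Flag varieties}
A \emph{flag variety} is a quotient $X=G/P$ of a connected reductive group by a parabolic subgroup.
Projective spaces and products of flag varieties are flag varieties.
Fix opposite Borel subgroups $B\subset P$ and $B^-$, and let $W$ be the Weyl group.
For $u\in W^P$, the Schubert variety $X_u=\overline{B^-uP/P}$ has codimension $\ell(u)$ and class $\sigma_u$.
The Poincar\'e dual basis $\{\sigma_u^\vee\}$ again consists of Schubert classes.

For a simple reflection $s$, define a linear operator on $\HH^\bullet(X)$ by
\[
\delta_s\sigma_u\;=\;\begin{cases}\sigma_{su}&\text{if }su<u,\\ 0&\text{if }su>u.\end{cases}
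\]
If $y=a_1\cdots a_k$ is a reduced word, put $\delta_y=\delta_{a_1}\cdots\delta_{a_k}$.
Then $\delta_y\sigma_u$ equals $\sigma_{yu}$ if $\ell(yu)=\ell(u)-\ell(y)$, and is zero otherwise.

\begin{remark}\label{rem:sweep}
Let $P_s^-\supset B^-$ be the minimal parabolic subgroup of $s$.
By the Bruhat decomposition, the multiplication map $P_s^-\times^{B^-}X_u\to X$ is birational onto $X_{su}$ if $su<u$, and has image $X_u$ if $su>u$ (see \cite[Chapter 2]{BK05}).
\end{remark}

The moduli space $\overline M_{0,3}(X,d)$ of stable maps is empty or is an irreducible projective variety of the expected dimension \cite{FP97,Tho98,KP01}.
Let $\Gamma_d\in\HH^\bullet(X^3)$ be the pushforward of its fundamental class under evaluation.
This class is invariant under permutations of the factors.
The Gromov--Witten invariants and the quantum product are
\[
\langle f,g,h\rangle_d=\int_{X^3}(f\otimes g\otimes h)\,\Gamma_d,
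\qquad
f*g=\sum_{w,d}\langle f,g,\sigma_w^\vee\rangle_d\,q^d\sigma_w .
\]
The terms with $d=0$ give the cup product.
For $f\in\QH^\bullet(X)$ we write $f\succeq0$ if $f$ is a nonnegative combination of the $q^d\sigma_w$.

\subsection{Irreducible classes}
We call a cohomology class of a flag variety \emph{irreducible} if it has the form $c[Y]$, where $c\ge0$ and $Y$ is an irreducible subvariety.
In particular, zero is irreducible, and every irreducible class is $\succeq0$.
The next lemma is essentially contained in \cite{GHMSW25}.

\begin{lemma}\label{lem:irr}
Let $\varphi\colon X'\to X$ be a morphism between flag varieties.
\begin{enumerate}[\rm (i)]
\item The maps $\varphi_*$ and $\varphi^*$ preserve irreducible classes.
\item External products and cup products of irreducible classes are irreducible.
\item Let $E$ be a globally generated vector bundle on $X$ with zero section $o$, and let $C\subset E$ be an irreducible subvariety.
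Then $o^*[C]$ is irreducible.
In particular, the top Chern class of $E$ is irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The claim for $\varphi_*$ is clear.
Let $Y\subset X$ be irreducible and $g\in G$ general.
By Kleiman's theorem \cite{Kle74}, $\varphi^{-1}(gY)$ is empty or generically reduced of pure expected dimension, and its class is $\varphi^*[Y]$.
By \cite[Lemma 2.1]{GHMSW25}, the irreducible components of $gY\times_XX'$ are algebraically equivalent in $Y\times X'$.
Hence all components of $\varphi^{-1}(gY)$ have the same class in $X'$.

(ii) A product of irreducible varieties is irreducible.
The cup product is the pullback of the external product along the diagonal.

(iii) Choose a vector space $U$ and a surjection of bundles $\rho\colon X\times U\to E$.
Then $\rho^{-1}(C)$ is irreducible with class $\rho^*[C]$.
Let $C'$ be its closure in $X\times\PP(U\oplus\CC)$.
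The pullback of $[C']$ along $x\mapsto(x,0)\in X\times U$ is $o^*[C]$, and (i) applies.
For the last assertion take $C=o(X)$.
\end{proof}

\subsection{Covolume polynomials}
If $\sum_{\alpha\le\mm}a_\alpha\hh^\alpha$ is an irreducible class on $\PP^\mm$, then $\sum_\alpha a_\alpha\ttt^\alpha$ is a \emph{covolume polynomial}; in general one also allows limits of these \cite{Alu24}.
We use two standard facts.

\begin{theorem}\label{thm:known}
\begin{enumerate}[\rm (i)]
\item Let $H_1,\dots,H_r$ be nef divisor classes on an irreducible projective variety $Y$, and let $\beta\in\NN^r$ with $|\beta|=\dim Y-2$.
The matrix $\big(\int_YH^\beta H_iH_j\big)_{i,j}$ has nonnegative entries and at most one positive eigenvalue \cite[Theorems 2.25 and 4.6]{BH20}.
\item A covolume polynomial $\sum_\alpha a_\alpha\ttt^\alpha$ has {\rm M}-convex support and is discretely log-concave, that is, $a_\alpha^2\ge a_{\alpha+\ee_i-\ee_j}a_{\alpha-\ee_i+\ee_j}$ {\rm(}see \cite[\S2]{Alu24} and \cite[\S5]{CLM24}{\rm)}.
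\end{enumerate}
\end{theorem}

An M-convex set consists of all lattice points of an integral generalized permutohedron.
So in (ii) each sequence $k\mapsto a_{\alpha+k(\ee_i-\ee_j)}$ has no internal zeros, and is therefore unimodal.

\section{Covolume polynomials with coefficients in cohomology}\label{sec:HR}

In this section we prove Theorem \ref{C}.
Throughout, $X$ is a flag variety.

\begin{definition}
A polynomial $F=\sum_\alpha f_\alpha\ttt^\alpha\in\HH^\bullet(X)[t_1,\dots,t_p]$ is an \emph{$X$-covolume polynomial} if there is $\mm\in\NN^p$ such that $f_\alpha=0$ unless $\alpha\le\mm$, and $\sum_\alpha f_\alpha\otimes\hh^\alpha$ is an irreducible class on $X\times\PP^\mm$.
\end{definition}

\begin{lemma}\label{lem:pair}
\begin{enumerate}[\rm (i)]
\item The coefficients of an $X$-covolume polynomial are irreducible classes.
\item Let $F_1,\dots,F_r$ be $X$-covolume polynomials in disjoint sets of variables, and let $\gamma$ be an irreducible class on $X^r$.
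Then $\int_{X^r}(F_1\otimes\cdots\otimes F_r)\,\gamma$ is the polynomial of an irreducible class on $\PP^{\mm_1}\times\cdots\times\PP^{\mm_r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient $f_\alpha$ is obtained from the class of $F$ by multiplying with $\hh^{\mm-\alpha}$ and pushing forward to $X$.
The polynomial in (ii) is obtained by taking an external product, multiplying with the pullback of $\gamma$, and pushing forward to the projective spaces.
Each step preserves irreducible classes by Lemma \ref{lem:irr}.
\end{proof}

\begin{theorem}\label{thm:HR}
Let $F=\sum_\alpha f_\alpha\ttt^\alpha$ be an $X$-covolume polynomial.
Let $\gamma$ be an irreducible class on $X\times X$ that is invariant under exchanging the factors, and put $(f,g)=\int_{X\times X}(f\otimes g)\,\gamma$.
For every $\alpha\in\NN^p$, the following hold:
\begin{enumerate}[\rm (i)]
\item The matrix $\big((f_{\alpha-\ee_i},f_{\alpha-\ee_j})-(f_\alpha,f_{\alpha-\ee_i-\ee_j})\big)_{i,j\in[p]}$ is positive semidefinite.
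\item $(f_\alpha,f_{\alpha+r\ee_i})\ge(f_{\alpha-\ee_i},f_{\alpha+(r+1)\ee_i})$ for all $i\in[p]$ and $r\ge0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:pair}(ii), there are $c\ge0$ and an irreducible subvariety $Y\subset\PP^\mm\times\PP^\mm$ with
\[
c[Y]\;=\;\sum_{\beta,\beta'}(f_\beta,f_{\beta'})\,\hh^\beta\hh'^{\beta'},
\]
where $\hh$ and $\hh'$ are the hyperplane classes of the two factors.
Equivalently,
\begin{equation}\label{eq:coeff}
(f_\beta,f_{\beta'})\;=\;c\int_Y\hh^{\mm-\beta}\,\hh'^{\,\mm-\beta'}
\qquad\text{for all }\beta,\beta'\in\ZZ^p\text{ with }\beta,\beta'\le\mm .
\end{equation}
These numbers are nonnegative, and they are symmetric in $\beta,\beta'$ by the assumption on $\gamma$.

(i) Consider the symmetric matrices
\[
A=\big((f_\alpha,f_{\alpha-\ee_i-\ee_j})\big)_{i,j},
\qquad
C=\big((f_{\alpha-\ee_i},f_{\alpha-\ee_j})\big)_{i,j}.
\]
Suppose first that $\alpha\not\le\mm$.
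Then $A=0$, and $f_{\alpha-\ee_i}\ne0$ for at most one $i$.
So $C$ is diagonal with nonnegative entries, and the claim holds.

Now let $\alpha\le\mm$.
We may assume $2|\mm-\alpha|=\dim Y-2$, since otherwise $A=C=0$.
By \eqref{eq:coeff}, the bilinear form
\[
Q(D,D')\;=\;c\int_Y\hh^{\mm-\alpha}\,\hh'^{\,\mm-\alpha}\,D\,D'
\]
on formal linear combinations of $h_1,\dots,h_p,h_1',\dots,h_p'$ has the matrix
\[
\begin{pmatrix}A&C\\ C&A\end{pmatrix}.
\]
By Theorem \ref{thm:known}(i), it has at most one positive eigenvalue.
Given $\xi\in\RR^p$, set
\[
D_-=\sum_i\xi_i(h_i-h_i'),\qquad D_+=\sum_i|\xi_i|(h_i+h_i').
\]
The block form gives $Q(D_-,D_+)=0$.
As all entries of the matrix are nonnegative, we also have $Q(D_+,D_+)\ge Q(D_-,D_-)$.
If $Q(D_-,D_-)$ were positive, then $Q$ would be positive definite on the plane spanned by $D_-$ and $D_+$, which is impossible.
Therefore
\[
2\,\xi^{\mathsf T}(A-C)\,\xi\;=\;Q(D_-,D_-)\;\le\;0 .
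\]

(ii) Put $a_k=(f_{\alpha+k\ee_i},f_{\alpha+(r-k)\ee_i})$ for $k\in\ZZ$.
These are the coefficients of the covolume polynomial of $c[Y]$ along a line on which one exponent increases and one decreases.
By Theorem \ref{thm:known}(ii), the sequence is unimodal, so $a_0\ge\min(a_{-1},a_{r+1})$.
By symmetry, $a_{-1}=a_{r+1}$.
\end{proof}

Note that only the class of $Y$ has to be symmetric, not the variety $Y$.

\begin{corollary}\label{cor:HR}
Let $\sum_\alpha f_\alpha\ttt^\alpha$ be an $X$-covolume polynomial.
For all $\alpha\in\NN^p$, $\xi\in\RR^p$, $i\in[p]$, and $r\ge0$, we have
\begin{gather}
\sum_{j,k}\xi_j\xi_k\,\big(f_{\alpha-\ee_j}*f_{\alpha-\ee_k}-f_\alpha*f_{\alpha-\ee_j-\ee_k}\big)\;\succeq\;0,\label{eq:HR}\\
f_\alpha*f_{\alpha+r\ee_i}-f_{\alpha-\ee_i}*f_{\alpha+(r+1)\ee_i}\;\succeq\;0.\label{eq:LC}
\end{gather}
The same inequalities hold for the cup product.
\end{corollary}

\begin{proof}
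Fix $w$ and $d$, and let $\gamma=\pr_{12*}\big(\Gamma_d\cdot\pr_3^*\sigma_w^\vee\big)$.
Since $\Gamma_d$ is irreducible, so is $\gamma$ by Lemma \ref{lem:irr}.
Since $\Gamma_d$ is symmetric, so is $\gamma$.
The associated pairing $(f,g)$ is the coefficient of $q^d\sigma_w$ in $f*g$.
Now apply Theorem \ref{thm:HR}, taking $d=0$ for the cup product.
\end{proof}

Discrete log-concavity in the direction $\ee_i-\ee_j$ does not lift to classes in this generality.

\begin{example}\label{ex:root}
Let $Z=(\PP^1)^3$ with hyperplane classes $x,y,z$, and let $\pi\colon Z\to X=\PP^1\times\PP^1$ forget the last factor.
The classes $x+z$ and $y+z$ define two maps $Z\to\PP^3$.
Together with $\pi$, they embed $Z$ in $X\times\PP^3\times\PP^3$, and
\[
f_{(3-a,\,3-b)}=\pi_*\big((x+z)^a(y+z)^b\big).
\]
Thus $f_{(1,3)}=2x$, $f_{(2,2)}=x+y$, and $f_{(3,1)}=2y$.
We get $f_{(2,2)}^2-f_{(1,3)}f_{(3,1)}=-2xy$.
\end{example}

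\section{Schubert classes and structure constants}\label{sec:Schubert}

In this section we construct $X$-covolume polynomials whose coefficients are Schubert classes, and we deduce Theorems \ref{A} and \ref{B}.

\begin{setup}\label{setup}
A \emph{string} is a sequence $(s_1,\dots,s_m)$ of distinct simple reflections which, in this order, form a subdiagram of type $A_m$ of the Dynkin diagram.
A \emph{system of strings} $\mathbf S$ is a possibly empty list of disjoint strings $(s_{i,1},\dots,s_{i,m_i})$, $i\in[p]$, such that reflections from different strings commute.
For $u\in W^P$, define
\[
F_u^{\mathbf S}(t_1,\dots,t_p)\;=\;\prod_{i=1}^p\Big((1+t_i\delta_{s_{i,m_i}})\cdots(1+t_i\delta_{s_{i,2}})(1+t_i\delta_{s_{i,1}})\Big)\,\sigma_u .
\]
We say that $u$ is \emph{admissible} for $\mathbf S$ if $s_{i,j}u>u$ for all $i$ and all $j\ge2$.
\end{setup}

Products of this shape in the nilCoxeter algebra go back to Fomin and Stanley \cite{FS94}.

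\begin{proposition}\label{prop:strings}
For every $u\in W^P$, the polynomial $F_u^{\mathbf S}$ is $X$-covolume.
If $u$ is admissible, then
\[
F_u^{\mathbf S}\;=\;\sum_{0\le\alpha\le\mm}(\delta_{c_\alpha}\sigma_u)\,\ttt^\alpha,
\qquad\text{where}\quad c_\alpha=\prod_{i=1}^ps_{i,\alpha_i}\cdots s_{i,2}s_{i,1}.
\]
In this case every nonzero coefficient is a single Schubert class $\sigma_{c_\alpha u}$.
\end{proposition}

\begin{proof}
Let $R\supset B^-$ be the parabolic subgroup whose Weyl group $W_R$ is generated by all the $s_{i,j}$.
Let $R'$, with $B^-\subset R'\subset R$, be the one given by the $s_{i,j}$ with $j\ge2$.
Then $R/B^-$ is a product of complete flag varieties of type $A$, and we have a projection
\[
\pi\colon R/B^-\longrightarrow R/R'\cong\PP^\mm .
\]
For $y\in W_R$, let $\Omega_y=\overline{B^-yB^-/B^-}\subset R/B^-$ be the Schubert variety of dimension $\ell(y)$.
Since $X_u$ is $B^-$-stable, we can form
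\[
Z\;=\;\big\{(x,rB^-)\in X\times R/B^-\;\big|\;x\in rX_u\big\}\;\cong\;R\times^{B^-}X_u .
\]
This is a locally trivial fibration over $R/B^-$ with fiber $X_u$.
So it is irreducible, and $[Z]\cdot(1\otimes[\Omega_y])$ is the class of its restriction $Z_y$ to $\Omega_y$.

Let $y=a_1\cdots a_k$ be a reduced word.
The Bott--Samelson resolution of $\Omega_y$ induces a birational morphism
\[
P_{a_1}^-\times^{B^-}\cdots\times^{B^-}P_{a_k}^-\times^{B^-}X_u\longrightarrow Z_y,
\]
whose composition with the projection to $X$ is multiplication.
Apply Remark \ref{rem:sweep} to $a_k,\dots,a_1$ in turn.
The multiplication map is birational onto $X_{yu}$ if $\ell(yu)=\ell(u)-k$, and it has an image of smaller dimension otherwise.
Hence
\begin{equation}\label{eq:sweep}
\pr_{X*}\big([Z]\cdot(1\otimes[\Omega_y])\big)\;=\;\delta_y\sigma_u .
\end{equation}

Next consider a single string $(s_1,\dots,s_m)$ with simple roots $\beta_1,\dots,\beta_m$.
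For $I\subset[m]$, let $c_I$ be the product of the $s_j$ with $j\in I$, with indices decreasing from left to right.
The elements covered by $c_I$ in Bruhat order are the $c_{I\setminus j}$ with $j\in I$.
We have $c_{I\setminus j}=c_Is_\beta$ for the root $\beta=\beta_k+\dots+\beta_j$, where $k$ is minimal with $\{k,\dots,j\}\subset I$.
The class $\pi^*h$ corresponds to the first fundamental weight, so Chevalley's formula reads
\[
\pi^*h\cdot[\Omega_{c_I}]\;=\;\sum_{j\ge1,\;[j]\subset I}[\Omega_{c_{I\setminus j}}].
\]
Start from $I=[m]$ and iterate.
After $j$ has been deleted, exactly the indices smaller than $j$ may be deleted next.
Thus every subset is reached exactly once, and
\begin{equation}\label{eq:chevalley}
\pi^*h^{m-a}\cdot[\Omega_{c_{[m]}}]\;=\;\sum_{|I|=a}[\Omega_{c_I}].
\end{equation}

Return to $p$ strings, and consider the irreducible class
\[
(\mathrm{id}\times\pi)_*[Z_{c_\mm}]\;=\;\sum_{\alpha\le\mm}f_\alpha\otimes\hh^\alpha\;\in\;\HH^\bullet(X\times\PP^\mm).
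\]
By the projection formula, $f_\alpha=\pr_{X*}\big([Z]\cdot(1\otimes\pi^*\hh^{\mm-\alpha}\cdot[\Omega_{c_\mm}])\big)$.
Applying \eqref{eq:chevalley} in each factor and then \eqref{eq:sweep}, we obtain
\[
f_\alpha\;=\;\sum_{|I_1|=\alpha_1,\;\dots,\;|I_p|=\alpha_p}\delta_{c_{I_1}}\cdots\delta_{c_{I_p}}\sigma_u ,
\]
where $c_{I_i}$ is formed from the $i$-th string.
This is the coefficient of $\ttt^\alpha$ in $F_u^{\mathbf S}$, which proves the first assertion.

Finally, suppose that $I_i\ne[\alpha_i]$ for some $i$.
Then there is $j\ge2$ with $j\in I_i$ and $j-1\notin I_i$.
The letter $s_{i,j}$ commutes with all letters to its right in $c_{I_1}\cdots c_{I_p}$.
If $u$ is admissible, then $\delta_{s_{i,j}}\sigma_u=0$, so this summand vanishes.
\end{proof}

\begin{theorem}\label{thm:constants}
Let $u_1,u_2,u_3\in W^P$, let $\mathbf S_1,\mathbf S_2,\mathbf S_3$ be systems of strings, and let $d$ be any degree.
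For disjoint sets of variables $\ttt_1,\ttt_2,\ttt_3$, the polynomial
\[
\big\langle F_{u_1}^{\mathbf S_1}(\ttt_1),\,F_{u_2}^{\mathbf S_2}(\ttt_2),\,F_{u_3}^{\mathbf S_3}(\ttt_3)\big\rangle_d
\]
is a covolume polynomial.
In particular, it has {\rm M}-convex support and is discretely log-concave.
If each $u_i$ is admissible for $\mathbf S_i$, then each of its nonzero coefficients is a single structure constant of $\QH^\bullet(X)$.
\end{theorem}

\begin{proof}
Combine Proposition \ref{prop:strings} with Lemma \ref{lem:pair}(ii) for $\gamma=\Gamma_d$, and apply Theorem \ref{thm:known}(ii).
\end{proof}

\begin{corollary}\label{cor:constants}
The inequalities of Theorem \ref{A} hold.
\end{corollary}

\begin{proof}
Take $\sigma_{u_3}=\sigma_w^\vee$ and let $\mathbf S_3$ be empty.
If $(s,t)$ is adapted to $u$, then $u$ is admissible for the string $(s,t)$, and
\begin{equation}\label{eq:three}
F_u^{(s,t)}(z)\;=\;\sigma_u+\sigma_{su}\,z+\sigma_{tsu}\,z^2 .
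\end{equation}
For part (i), use the string $(s,t)$ for $u$ and the string $(s',t')$ for $v$.
For part (ii), use both strings for $u$ and none for $v$.
Here the strings are disjoint because $s$ and $t$ do not commute, and $\delta_s\delta_{s'}\sigma_u=\sigma_{ss'u}$ because $s$ and $s'$ are commuting left descents of $u$.
In both cases we obtain a covolume polynomial in two variables, and the assertion is $a_{(1,1)}^2\ge a_{(2,0)}a_{(0,2)}$.
\end{proof}

\begin{example}\label{ex:Grassmannian}
Let $X$ be the Grassmannian of $k$-planes in $\CC^n$, with Schubert classes indexed by partitions in the $k\times(n-k)$ rectangle.
Let $i<j$, and suppose that $\lambda\pm(\ee_i-\ee_j)$ are both such partitions.
Their union is $\Lambda=\lambda+\ee_i+\ee_j$.
Put $b_r=k+\Lambda_r-r$.
The left descents of $\Lambda$ are the simple transpositions $s_{b_r}$ for which row $r$ ends in a corner.
The numbers $b_r$ strictly decrease, and they drop by at least three after rows $i$ and $j$.
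So $(s_{b_i},s_{b_i-1})$ and $(s_{b_j},s_{b_j-1})$ commute and are adapted to $\Lambda$.
Theorem \ref{A}(ii) gives Okounkov's inequality for quantum Littlewood--Richardson coefficients along every root:
\[
\big(N_{\lambda,\mu}^{\nu,d}\big)^2\;\ge\;N_{\lambda+\ee_i-\ee_j,\,\mu}^{\nu,d}\;N_{\lambda-\ee_i+\ee_j,\,\mu}^{\nu,d}.
\]
\end{example}

\begin{theorem}\label{thm:classes}
For every $u\in W^P$ and every system of strings $\mathbf S$, the coefficients of $F_u^{\mathbf S}$ satisfy \eqref{eq:HR} and \eqref{eq:LC}.
In particular, if $(s,t)$ is adapted to $u$, then $\sigma_{su}*\sigma_{su}-\sigma_u*\sigma_{tsu}\succeq0$.
\end{theorem}

\begin{proof}
This follows from Proposition \ref{prop:strings}, Corollary \ref{cor:HR}, and \eqref{eq:three}.
\end{proof}

\begin{example}\label{ex:adapted}
Let $X=\Fl_n$ with $n$ large, so that we may compute with Schubert polynomials.
The pair $(s_2,s_1)$ is adapted to $u=3142$, and
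\[
\fS_{2143}^2-\fS_{3142}\,\fS_{1243}\;=\;x_1^3(x_1+x_2+x_3)\;=\;\fS_{51234}+\fS_{4132}.
\]
For $u=321$ and $(s,t)=(s_1,s_2)$, we have $tsu<su<u$ but $tu<u$.
Here
\[
\fS_{312}^2-\fS_{321}\,\fS_{213}\;=\;x_1^4-x_1^3x_2
\]
is not Schubert positive.
Theorem \ref{thm:classes} still applies, with middle coefficient $\fS_{312}+\fS_{231}$.
\end{example}

\section{Equivariant classes and Grothendieck polynomials}\label{sec:equiv}

In this section we return to the setting of \cite{CLM24}; see \cite{AF24} for background on equivariant cohomology.
Let $T=(\CC^*)^m\times(\CC^*)^n$ act on $\Mat_{m,n}$ by $(g,h)\cdot M=gMh^{-1}$.
For a $T$-subvariety $Y$, let $C_Y(\xx,\yy)$ be its equivariant class, with the convention that the entry $(i,j)$ has weight $x_i-y_j$.

\begin{definition}
Let $\mathcal B$ be a linearly independent subset of $\RR[\xx]$.
We say that $\sum_\alpha f_\alpha(\xx)\yy^\alpha$ is \emph{log-concave with respect to $\mathcal B$} if the left-hand sides of \eqref{eq:HR} and \eqref{eq:LC}, formed with the product of polynomials, are always nonnegative combinations of elements of $\mathcal B$.
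\end{definition}

\begin{theorem}\label{thm:matrices}
Let $Y\subset\Mat_{m,n}$ be an irreducible $T$-subvariety.
Then $C_Y(\xx,-\yy)$ is log-concave with respect to:
\begin{enumerate}[\rm (i)]
\item the monomials in $\xx$;
\item the Schubert polynomials in $\xx$, if $Y$ is stable under left multiplication by invertible lower triangular matrices;
\item the Schur polynomials in $\xx$, if $Y$ is stable under left multiplication by $\mathrm{GL}_m$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $N$ be large.
In case (i), let $X=(\PP^N)^m$ with hyperplane classes $x_1,\dots,x_m$, and let $\mathscr V$ be the direct sum of the corresponding line bundles.
In case (ii), let $X$ be the variety of flags $\mathscr S_1\subset\dots\subset\mathscr S_m\subset\CC^N$ with $\dim\mathscr S_i=i$.
Here put $x_i=c_1\big((\mathscr S_i/\mathscr S_{i-1})^\vee\big)$ and $\mathscr V=\mathscr S_m^\vee$.
The quotients $\mathscr V\to\mathscr S_i^\vee$ reduce the structure group of $\mathscr V$ to the lower triangular matrices.

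In both cases, the bundle
\[
E=\mathscr Hom\Big(\bigoplus_{j=1}^n\mathscr O(-h_j),\;\mathscr V\Big)
\]
on $X\times(\PP^N)^n$ is globally generated.
Its fiber is $\Mat_{m,n}$, and its structure group preserves $Y$.
So $Y$ determines an irreducible subvariety of $E$, whose class restricts to $C_Y(\xx,-\hh)$ on the zero section.
By Lemma \ref{lem:irr}(iii), $C_Y(\xx,-\yy)$ is an $X$-covolume polynomial in $\yy$, and Corollary \ref{cor:HR} applies.

For $N$ large, the map $\RR[\xx]\to\HH^\bullet(X)$ is an isomorphism in polynomial degrees at most $2\operatorname{codim}Y$.
In these degrees the Schubert classes correspond to monomials in case (i), and to Schubert polynomials in case (ii).
This proves (i) and (ii).
In case (iii) all $f_\alpha$ are symmetric in $\xx$.
The Schubert expansion of a symmetric polynomial is its Schur expansion, so (iii) follows from (ii).
\end{proof}

For $u\le w$ in $S_n$, the double Richardson polynomial of \cite{CLM24} is
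\[
\fR_{w/u}(\xx,\yy)\;=\;\fS_u(\xx,y_1,\dots,y_n)\;\fS_{w_0w}(\xx,y_n,\dots,y_1).
\]
For $w=w_0$ it is the double Schubert polynomial of $u$.

\begin{corollary}\label{cor:Richardson}
The polynomial $\fR_{w/u}(\xx,-\yy)$, viewed as a polynomial in $\yy$, is log-concave with respect to the Schubert polynomials in $\xx$.
So is $\fR_{w/u}(x_1+z,\dots,x_n+z,\mathbf 0)$, viewed as a polynomial in $z$.
\end{corollary}

\begin{proof}
A double Schubert polynomial is the equivariant class of a matrix Schubert variety \cite{KM05}, which is irreducible and stable under lower triangular matrices.
Reversing the order of the columns preserves both properties.
Take $X$ as in case (ii) of the preceding proof.
Both factors of $\fR_{w/u}(\xx,-\hh)$ are then irreducible classes on $X\times(\PP^N)^n$.
By Lemma \ref{lem:irr}, so are their product and its pullback along the diagonal $X\times\PP^N\to X\times(\PP^N)^n$.
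This pullback gives the second polynomial, because double Schubert polynomials are unchanged when one constant is added to all the $x_i$ and $y_j$.
We conclude by Corollary \ref{cor:HR}.
\end{proof}

Let $\partial_i$ be the $i$-th divided difference operator.
The Grothendieck polynomials are defined by $\fG_{w_0}=x_1^{n-1}x_2^{n-2}\cdots x_{n-1}$ and $\fG_{ws_i}=\partial_i\big((1-x_{i+1})\fG_w\big)$ for $ws_i<w$.
They are stable under the inclusions $S_n\subset S_{n+1}$.
Write $\fG_w=\sum_k(-1)^k\fG_{w,k}$, with $\fG_{w,k}$ homogeneous of degree $\ell(w)+k$.
In the next proof, the choice of reduced word and the grouping of linear factors into top Chern classes follow the idea of \cite{NW26}.

\begin{theorem}\label{thm:Grothendieck}
For every permutation $w$ and all $k\le l$, the polynomial
\[
\fG_{w,k}\,\fG_{w,l}\;-\;\fG_{w,k-1}\,\fG_{w,l+1}
\]
is a nonnegative combination of Schubert polynomials.
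\end{theorem}

\begin{proof}
Choose $n$ so large that $w$, and every permutation in the Schubert expansion of the displayed polynomial, lies in $S_n$.
It suffices to prove positivity in the cohomology of $X=\Fl_n$.
There $x_i=c_1\big((\mathscr S_i/\mathscr S_{i-1})^\vee\big)$, and $\fG_{w_0}$ is the class $\eta$ of a point.
Moreover $\partial_i=p_i^*p_{i*}$, where $p_i$ forgets $\mathscr S_i$.

Put $\mathscr D_if=\partial_i\big((z+x_{i+1})f\big)$.
For a reduced word $w_0w=s_{i_1}\cdots s_{i_L}$, homogenizing the recursion and changing the signs of the $x_i$ gives
\[
F\;:=\;\sum_k\fG_{w,k}\,z^{L-k}\;=\;\mathscr D_{i_L}\cdots\mathscr D_{i_1}\eta\;\in\;\HH^\bullet(X)[z].
\]
We use the reduced word of the form $B_{n-1}B_{n-2}\cdots B_1$, in which each block $B_a=s_as_{a+1}\cdots s_{b-1}$ is an increasing run.
Here $b\ge a$ depends on $a$, and the block is empty if $b=a$.

Let $f$ be the result of applying the operators of the blocks $B_{n-1},\dots,B_{a+1}$ to $\eta$.
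These operators commute with multiplication by $x_1,\dots,x_a$, and $x_j\eta=0$ for all $j$.
Hence $x_jf=0$ for $j\le a$.
Since multiplication by $z+x_{i+1}$ commutes with $\partial_{i'}$ for $i'<i$, we get
\[
z^a\,\mathscr D_{b-1}\cdots\mathscr D_af
\;=\;\partial_{b-1}\cdots\partial_a\Big(z^a\prod_{j=a+1}^b(z+x_j)\,f\Big)
\;=\;\partial_{b-1}\cdots\partial_a\Big(\prod_{j=1}^b(z+x_j)\,f\Big).
\]
Interpret $z$ as the hyperplane class of $\PP^N$, with $N$ large.
The last product is the top Chern class of the globally generated bundle $\mathscr S_b^\vee\otimes\mathscr O(1)$ on $X\times\PP^N$.
By Lemma \ref{lem:irr}, multiplication by this class and the operators $\partial_i$ preserve irreducible classes.
Induction over the blocks shows that $z^MF$ is an $X$-covolume polynomial, where $M=\binom n2$.
The theorem now follows from \eqref{eq:LC}.
\end{proof}

For Grassmannians, the inequalities of \cite{LPP07} compare Schubert classes in all directions.
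By Example \ref{ex:root}, an extension to other flag varieties would need more than irreducibility.

\begin{question}\label{q}
Let $u$ be admissible for a system of strings, and put $f_\alpha=\delta_{c_\alpha}\sigma_u$ for $0\le\alpha\le\mm$.
Is $f_{(\alpha+\beta)/2}^{\,2}-f_\alpha f_\beta\succeq0$ whenever $\alpha+\beta\in2\NN^p$?
\end{question}

\end{document}
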